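\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wh}{\widehat}
\newcommand{\om}{{\Omega}}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\ind}{\mathbf{1}}

\begin{document}
\title[Directional maximal functions]{Sharp bounds for directional maximal functions over arbitrary sets of directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal functions formed from averages over line segments of all lengths, or from directional singular integrals, in $N$ arbitrary directions of $\R^n$, $n\geq 3$, have $L^2$-norm $O(N^{\frac{n-2}{2(n-1)}})$. For directions on a variety of dimension $d\geq 2$ the bound is $O(N^{\frac{d-1}{2d}})$, and for averages along an algebraic curve of directions it is $O(\log N)$. All three bounds are optimal.
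\end{abstract}

\maketitle

\section{Introduction}
We study two maximal functions attached to a finite set $\om$ of nonzero vectors in $\R^n$. The first one is
\[ M_\om f(x)=\max_{v\in\om}M_vf(x),\qquad M_vf(x)=\sup_{h>0}\frac1{2h}\int_{-h}^h|f(x-tv)|\,dt. \]
For the second one, fix $m\in C^\infty(\R\setminus\{0\})$ with $|m^{(\alpha)}(t)|\leq C_\alpha|t|^{-\alpha}$ for every $\alpha\geq0$, and put
\[ T_\om f(x)=\max_{v\in\om}|T_vf(x)|,\qquad \wh{T_vf}(\xi)=m(v\cdot\xi)\wh f(\xi). \]
The choice $m=-i\operatorname{sgn}$ gives the maximal directional Hilbert transform $H_\om$.

Jongchon Kim \cite{K} proved that both operators have $L^2$-norm $O((\#\om)^{\frac{n-2}{2(n-1)}})$ when $n\geq3$ and $\om$ is equidistributed, that is, a maximal $\delta$-separated subset of $\Sp^{n-1}$. Our first result is that no hypothesis on $\om$ is needed. Throughout, $\norm{T}_{L^p}$ is the operator norm on $L^p(\R^n)$. Constants implied by $\les$ may depend on $n$, on the $C_\alpha$ and on the exponents involved, but not on $\om$.

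\begin{theorem}\label{thm:main}
Let $n\geq3$ and $1<p\leq2$. For every set $\om\subset\Sp^{n-1}$ of $N$ directions,
\[ \norm{M_\om}_{L^p}+\norm{T_\om}_{L^p}\les N^{\frac{n-p}{p(n-1)}}. \]
\end{theorem}

It was asked in \cite{K} for an extension that also covers directions on a subvariety. We obtain it, again without loss. A semialgebraic set has \emph{complexity at most $B$} if it lies in a Euclidean space of dimension at most $B$ and is a Boolean combination of sign conditions on at most $B$ polynomials of degree at most $B$.

\begin{theorem}\label{thm:var}
Let $Z\subset\R^n\setminus\{0\}$ be a semialgebraic set of dimension at most $d$ and complexity at most $B$, and let $\om\subset Z$ have $N$ elements. If $d\geq2$ and $1<p\leq 2$, then
\begin{equation}\label{eqn:var}
\norm{M_\om}_{L^p}+\norm{T_\om}_{L^p}\les_B N^{\frac{d+1-p}{pd}}.
\end{equation}
If $d=1$, then
\begin{equation}\label{eqn:curve}
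\norm{M_\om}_{L^2}\les_B\log(2N).
\end{equation}
\end{theorem}

None of these estimates can be improved. If $\om$ is a maximal $\delta$-separated subset of $\Sp^d$, then $N\sim\delta^{-d}$, and the indicator of a ball of radius $2\delta$ shows that $M_\om$ and $H_\om$ have norm $\gtrsim\delta^{1-(d+1)/p}$ on $L^p(\R^{d+1})$. For $d=1$, the function $|x|^{-1}\ind_{\{\delta<|x|<1\}}$ gives $\norm{M_\om}_{L^2}\gtrsim\log N$. Adding dummy variables does not change these norms.

We now review earlier work; see \cite{DPsurvey} for a survey. In the plane, the sharp bound $O(\log N)$ for arbitrary $\om$ is due to Katz \cite{Katz} for $M_\om$ and to Demeter \cite{Dem0} for $T_\om$. Alfonseca, Soria and Vargas \cite{ASV} derived Katz's theorem from an almost-orthogonality principle. Christ, Duoandikoetxea and Rubio de Francia \cite{CDR} proved a logarithmic bound for $H_\om$ along curves in $\R^n$, and they expected an analogue for $M_\om$. For algebraic curves, \eqref{eqn:curve} is that analogue.

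In higher dimensions, Joonil Kim \cite{Kim} found the sharp $L^2$-bound for $H_\om$ when $\om$ is a Cartesian product of sets of equal size. For arbitrary $\om$, the case $p=2$ of Theorem \ref{thm:main} and of \eqref{eqn:var} was known with an additional factor $N^\epsilon$ for two special operators. These are the averages of one fixed length, treated by Demeter \cite{Dem} and Di Plinio--Parissis \cite{DPavg}, and $H_\om$, treated by Kim--Pramanik \cite{KP}. In $\R^3$ their losses are logarithmic or smaller, but still unbounded. The closest result to ours is the recent paper of Di Plinio and Parissis \cite{DPcurve}. They bound $\norm{M_\om}_{L^2}$ and $\norm{T_\om}_{L^2}$ by $\exp(C\sqrt{\log N})$ on algebraic curves and by $N^{1/4}(\log N)^C$ for arbitrary directions in $\R^3$, and they raise the question of higher-dimensional varieties and of $n\geq4$. To our knowledge, even the correct power of $N$ for $M_\om$ and $T_\om$ was unknown for $n\geq4$.

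Theorem \ref{thm:main} is a special case of Theorem \ref{thm:var}, but it has a much shorter proof, which we give first. It rests on an almost-orthogonality principle that involves no distances between directions. A \emph{tree} on a finite set is a sequence of partitions $\cP_0,\dots,\cP_L$, each refining the previous one, with $\cP_L$ the partition into singletons. Parts at different levels are regarded as different. For $Q\in\cP_l$ with $l\geq1$, let $Q^+\in\cP_{l-1}$ be the part containing $Q$. We shall attach a set $W_Q\subset\R^n$ to each part, always with the conventions
\begin{equation}\label{eqn:conv}
W_{Q^+}=\R^n\ \text{ for } Q\in\cP_0,\qquad W_Q=\emptyset\ \text{ for } Q\in\cP_L.
\end{equation}
Let $R_W$ be the Fourier multiplier operator with symbol $\ind_W$.

\begin{theorem}\label{thm:ortho}
Let $\cP_0,\dots,\cP_L$ be a tree on $\om$. For $Q\in\cP_l$ with $l<L$, let $\Gamma_Q\supset Q$ be a convex cone generated by at most $k$ vectors, and let $W_Q$ be the set of $\xi$ such that $v\mapsto v\cdot\xi$ takes both a positive and a negative value on $\Gamma_Q$. Then for every $\epsilon>0$,
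\begin{align}
\norm{M_\om f}_2&\les_k\sum_{l=0}^L\Big(\sum_{Q\in\cP_l}\norm{R_{W_{Q^+}}|f|\,}_2^2\Big)^{1/2},\label{eqn:orthoM}\\
\norm{T_\om f}_2&\les_{k,\epsilon}\sum_{l=0}^L\Big(\sum_{Q\in\cP_l}(\#Q)^\epsilon\norm{R_{W_{Q^+}}f}_2^2\Big)^{1/2}.\label{eqn:orthoT}
\end{align}
\end{theorem}

The point is that for $\xi\notin W_Q$, the Poisson multiplier $e^{-h|v\cdot\xi|}$ factors exactly into Poisson multipliers along the generators of $\Gamma_Q$. This is familiar from Hardy spaces on tubes over polygonal cones \cite[Chapter III]{SW}, and domination by iterated one-dimensional maximal functions is a theme of \cite{NSW}. Thus only exact crossings by hyperplanes matter, as for $H_\om$ in \cite{Kim,KP}. We choose the tree depending on $f$, by means of Chazelle's hierarchical cuttings \cite{Ch}.

On a variety we use Guth's polynomial partitioning \cite{Guth} instead; polynomial partitions of the directions were introduced in \cite{DPavg}. The generators of $\Gamma_Q$ are replaced by generalized derivatives in the sense of Chebyshev systems, which appear in a different way in \cite{DPcurve}. The loss $N^\epsilon$ is then removed by a chaining argument, similar to those of discrepancy theory \cite{Mat}, and by a weak form of Sharir's theorem on lower envelopes \cite{Sh}.

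Our results have three limitations. First, we say nothing new about $p>2$, beyond what interpolation gives. The conjectured bound $O_\epsilon(N^\epsilon)$ at $p=n$ contains the Nikodym maximal conjecture. Second, we do not track the dependence on $B$, whereas the constant in \cite{DPcurve} is polynomial in the degree of the curve. Third, for $T_\om$ on curves, \eqref{eqn:curve} and the comparison $\norm{T_\om}_{L^2}\les\log(2N)\norm{M_\om}_{L^2}$ from \cite{DPcurve} give $O(\log^2(2N))$, and we do not know whether this is optimal.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Here we take Theorem \ref{thm:ortho} for granted. For nonzero $f\in L^2$, let $\mu_f$ be the absolutely continuous probability measure on $\R^n$ given by
\[ \mu_f(W)=\norm{R_Wf}_2^2/\norm f_2^2. \]

\begin{lem}\label{lem:sum}
Let $d\geq2$ and $\rho>1$, and let $L$ be the least integer with $\rho^{dL}\geq N$. Suppose that a tree on a set of $N$ elements satisfies
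\begin{equation}\label{eqn:tree}
\#\cP_l\les\rho^{dl}\quad\text{and}\quad\mu_f(W_Q)\les\rho^{-l}\qquad(Q\in\cP_l,\ 0\leq l<L).
\end{equation}
If $0<\beta\leq1$ and $\beta\neq1-1/d$, then
\[ \sum_{l=0}^L\Big(\sum_{Q\in\cP_l}(\#Q)^\beta\mu_f(W_{Q^+})\Big)^{1/2}\les_{\rho,\beta} N^{\frac12\max(\beta,\,1-1/d)}. \]
\end{lem}
\begin{proof}
The bound $\#\cP_l\les\rho^{dl}$ also holds for $l=L$. By H\"older's inequality, the inner sum is $\les N^\beta(\#\cP_l)^{1-\beta}\rho^{-l}\les N^\beta\rho^{l(d-1-d\beta)}$. This is a nonconstant geometric progression in $l$. Its first term is $N^\beta$ and its last term is comparable to $N^{1-1/d}$.
\end{proof}

\subsection{The case $p=2$}
Let $d=n-1$ and $N\geq 2$. We use the following theorem of Chazelle \cite{Ch}; see also \cite[Lemma 2.7]{CZ}. There is $\rho=\rho(d)>1$ such that, for any finite set $H$ of hyperplanes in general position in $\R^d$ and any $L$ with $\rho^L\leq\#H$, there are collections $\Xi_0,\dots,\Xi_L$ with these properties:
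\begin{itemize}
\item $\Xi_l$ consists of $O(\rho^{dl})$ closed, possibly unbounded, $d$-dimensional simplices, which have disjoint interiors and cover $\R^d$;
\item each simplex of $\Xi_{l+1}$ is contained in a simplex of $\Xi_l$;
\item the interior of each simplex of $\Xi_l$ meets at most $\rho^{-l}\#H$ members of $H$.
\end{itemize}
The intersection of such a simplex with $[-1,1]^d$ has at most $k=k(d)$ vertices.

After splitting $\om$ into $2n$ pieces and permuting and reflecting coordinates, we may assume that each $v\in\om$ is a positive multiple of $(y_v,1)$ with $y_v\in[-1,1]^d$. Fix $f$, with $f\geq0$ in the case of $M_\om$, and let $L$ be as in Lemma \ref{lem:sum}. The sets
\[ W=\{\xi: w_i\cdot\xi>0>w_j\cdot\xi\text{ for some } i,j\},\qquad w_1,\dots,w_k\in\R^n, \]
form a class of finite VC-dimension. By the uniform law of large numbers \cite{VC}, a large random sample $X$ from $\mu_f$ satisfies, with positive probability,
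\[ \mu_f(W)\leq\frac{\#(W\cap X)}{\#X}+\frac1N\qquad\text{for all such } W. \]
The hyperplanes $\{y:(y,1)\cdot\xi=0\}$, $\xi\in X$, are almost surely in general position. We apply Chazelle's theorem to them.

Assign each $v$ to one simplex of $\Xi_{L-1}$ containing $y_v$, and to the simplices of $\Xi_0,\dots,\Xi_{L-2}$ that contain this one. For $l<L$, let $\cP_l$ group together the directions assigned to the same simplex of $\Xi_l$, and let $\cP_L$ consist of singletons. If $Q\in\cP_l$ corresponds to $\Delta\in\Xi_l$, let $\Gamma_Q$ be the cone over $(\Delta\cap[-1,1]^d)\times\{1\}$. The hyperplane of any $\xi\in W_Q\cap X$ meets the interior of $\Delta$, so
\[ \mu_f(W_Q)\leq\rho^{-l}+N^{-1}\leq2\rho^{-l}. \]
Thus \eqref{eqn:tree} holds. Since $1/4<1-1/d$, Theorem \ref{thm:ortho} and Lemma \ref{lem:sum} with $\epsilon=\beta=1/4$ bound $\norm{M_\om f}_2$ and $\norm{T_\om f}_2$ by a constant times $N^{\frac{d-1}{2d}}\norm f_2$. This is the desired estimate.

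\subsection{The case $1<p<2$}\label{sec:interp}
By the one-dimensional theory and Fubini's theorem, $M_v$ and $T_v$ are of weak type $(1,1)$ uniformly in $v$. Hence $M_\om$ and $T_\om$ are of weak type $(1,1)$ with constant $O(N)$. Marcinkiewicz interpolation with the $L^2$-bound, with $\theta=2-2/p$, gives the bound
\[ N^{1-\theta}N^{\theta\frac{d-1}{2d}}=N^{\frac{d+1-p}{pd}} \]
on $L^p$. This completes the proof.

\section{Almost-orthogonality principle: Proof of Theorem \ref{thm:ortho}}\label{sec:ortho}
We treat the two operators together. A \emph{gauge} on the vectors $w_1,\dots,w_k\in\R^n$ is a function
\[ \nu(\xi)=\sum_{i=1}^k\lambda_i|w_i\cdot\xi|,\qquad\lambda_i\geq0. \]
The vectors need not be independent. We define $U_\nu$ in one of two ways:
\[ \text{(A)}\quad U_\nu f=\sup_{h\in2^{\Z}}|e^{-h\nu(D)}f|,\qquad\qquad\text{(S)}\quad U_\nu f=|\psi(\nu(D))f|. \]
In case (S), $\psi(0)=0$, and $\psi$ is one of the two functions $m(\pm t)$ for $t>0$. In both cases $U_\nu$ is sublinear, and
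\begin{equation}\label{eqn:local}
U_\nu f=U_{\nu'}f\quad\text{if $\nu=\nu'$ almost everywhere on }\{\wh f\neq0\}.
\end{equation}
Note that
\[ e^{-h|v\cdot D|}f(x)=\frac1\pi\int f(x-tv)\frac{h\,dt}{h^2+t^2}. \]
For $\nu(\xi)=|v\cdot\xi|$ we therefore have, in case (A) and in the two versions of case (S) respectively,
\begin{equation}\label{eqn:dom}
M_vf\les U_\nu|f|,\qquad|T_vf|\leq\sum_\pm U^\pm_\nu R_{\{\pm v\cdot\xi>0\}}f.
\end{equation}

\begin{lem}\label{lem:frame}
Let $\nu_1,\dots,\nu_s$ be gauges on the same $k$ vectors. Then
\[ \norm{\max_jU_{\nu_j}f}_2^2\les_k\norm f_2^2\ \text{ in case (A)},\qquad\norm{\max_jU_{\nu_j}f}_2^2\les_{k,\epsilon}s^\epsilon\norm f_2^2\ \text{ in case (S)}, \]
for every $\epsilon>0$.
\end{lem}
\begin{proof}
We may assume that the $w_i$ are unit vectors. In case (A), we have $e^{-h\nu(D)}=\prod_ie^{-h\lambda_i|w_i\cdot D|}$, so $U_\nu f\leq M_{w_1}\cdots M_{w_k}f$ for every gauge $\nu$ on these vectors.

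In case (S) we use a crude form of the square function reduction in \cite{Dem0,K}, once in each direction $w_i$. Take a real smooth $\chi$, supported in $\{1/2\leq|t|\leq2\}$, with $\sum_{l\in\Z}\chi(2^{-l}t)^2=1$ for $t\neq0$. Let $L^i_l=\chi(2^{-l}w_i\cdot D)$. The vector-valued Littlewood--Paley inequality \cite[Proposition 6.1.4]{Gr} and duality, applied on lines parallel to $w_i$, give
\[ \Big\|\Big(\sum_j|g_j|^q\Big)^{1/q}\Big\|_2\les_q\Big\|\Big(\sum_j\Big(\sum_l|L_l^ig_j|^2\Big)^{q/2}\Big)^{1/q}\Big\|_2,\qquad2\leq q<\infty. \]
Consequently, for any $s$ functions $g_j$,
\[ \norm{\max_j|g_j|}_2^2\les_qs^{2/q}\sum_l\norm{\max_j|L^i_lg_j|}_2^2. \]
We use this for $i=1,\dots,k$ in turn. With $f_{\mathbf l}=L^1_{l_1}\cdots L^k_{l_k}f$, the result is
\[ \norm{\max_jU_{\nu_j}f}_2^2\les_{k,q}s^{2k/q}\sum_{\mathbf l\in\Z^k}\norm{\max_j|\psi(\nu_j(D))f_{\mathbf l}|}_2^2. \]
On the region $|\eta_i|\sim2^{l_i}$, $1\leq i\leq k$, of $\R^k$, we have
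\[ \Big|\partial_\eta^\alpha\psi\Big(\sum_i\lambda_i|\eta_i|\Big)\Big|\les_\alpha\prod_i2^{-l_i\alpha_i} \]
uniformly in $\lambda$. Inserting a smooth cutoff to this region and taking the inverse Fourier transform in $\eta$, we obtain
\[ |\psi(\nu_j(D))f_{\mathbf l}(x)|\les\int_{\R^k}\Big|f_{\mathbf l}\Big(x-\sum_i\tau_iw_i\Big)\Big|\prod_i\frac{2^{l_i}}{(1+2^{l_i}|\tau_i|)^2}\,d\tau. \]
The right side does not depend on $j$ and has $L^2$-norm $O(\norm{f_{\mathbf l}}_2)$. Since $\sum_{\mathbf l}\norm{f_{\mathbf l}}_2^2=\norm f_2^2$, it remains to take $q$ large.
\end{proof}

\begin{lem}\label{lem:tree}
Let $V_j\geq0$ be finitely many sublinear operators. Consider a tree on the index set, and measurable sets $W_Q$ obeying \eqref{eqn:conv}. Suppose that for every part $Q$,
\begin{equation}\label{eqn:node}
\norm{\max_{j\in Q}V_jg}_2^2\leq\Lambda(\#Q)\norm g_2^2\quad\text{whenever $\wh g=0$ on $W_Q$}.
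\end{equation}
Then
\[ \norm{\max_jV_jf}_2\leq\sum_{l=0}^L\Big(\sum_{Q\in\cP_l}\Lambda(\#Q)\norm{R_{W_{Q^+}}f}_2^2\Big)^{1/2}. \]
\end{lem}
\begin{proof}
Let $Q_0\supset\dots\supset Q_L$ be the parts containing $j$, and put
\[ E_{Q_l}=(W_{Q_0}\cap\dots\cap W_{Q_{l-1}})\setminus W_{Q_l}\subset W_{Q_l^+}, \]
where the empty intersection is $\R^n$. This set depends only on $Q_l$. Since $W_{Q_L}=\emptyset$, the sets $E_{Q_0},\dots,E_{Q_L}$ partition $\R^n$. Hence
\[ \max_jV_jf\leq\sum_{l=0}^L\Big(\sum_{Q\in\cP_l}\max_{j\in Q}(V_jR_{E_Q}f)^2\Big)^{1/2}. \]
Take $L^2$-norms and apply \eqref{eqn:node}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ortho}]
We verify \eqref{eqn:node} for the operators $U_{|v\cdot\xi|}$ of case (A), with $\Lambda\les1$, and for the operators $|T_v\,\cdot|$, with $\Lambda(s)\les s^\epsilon$. At level $L$ this is clear. Otherwise, let $w_1,\dots,w_k$ generate $\Gamma_Q$, and write each $v\in Q$ as $\sum_i\lambda_i(v)w_i$ with $\lambda_i(v)\geq0$. The complement of $W_Q$ is a disjoint union of two sets $E_\pm$ such that $\pm w_i\cdot\xi\geq0$ on $E_\pm$ for all $i$. On $E_\pm$ we have
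\[ \pm v\cdot\xi=|v\cdot\xi|=\sum_i\lambda_i(v)|w_i\cdot\xi|. \]
So \eqref{eqn:node} follows from \eqref{eqn:local} and Lemma \ref{lem:frame}, applied to $R_{E_\pm}g$. Lemma \ref{lem:tree} and \eqref{eqn:dom} now give \eqref{eqn:orthoM} and \eqref{eqn:orthoT}.
\end{proof}

\section{Directions on a variety: Proof of Theorem \ref{thm:var}}\label{sec:var}
From now on, implicit constants may also depend on $d$ and $B$. A semialgebraic set is called \emph{tame} if its complexity is bounded in terms of $n,d,B$, and a map is tame if its graph is. No condition is placed on the coefficients of the defining polynomials. We use the following standard facts \cite{BPR,vdD}.
\begin{itemize}
\item Sets defined from tame sets by first-order formulas of bounded length are tame.
\item A tame set has $O(1)$ connected components, and they are path connected.
\item If $X$ is a nonempty semialgebraic set, then $\dim(\overline X\setminus X)<\dim X$.
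\item A tame set splits into $O(1)$ tame cells. A coordinate projection maps a cell of dimension $d$ homeomorphically onto an open cell of $\R^d$. An open cell meets each line parallel to the last axis in an open interval, possibly empty.
\item In $\R^d$, the cells can be chosen so that $O(1)$ given tame functions are $C^1$, and are positive, negative or identically zero, on each open cell.
\end{itemize}

\subsection{A more general statement}
Fix case (A) or case (S). Let $Z$ be a semialgebraic set of dimension at most $d$, let $w_1,\dots,w_k:Z\to\R^n$ be semialgebraic maps, and let $S\subset Z\times\R^n$ be semialgebraic. Assume that $k$ and all the complexities are at most $B$. Given any points $y_1,\dots,y_N\in Z$ and any numbers $\lambda_{ij}\geq0$, put
\[ V_j=U_{\nu_j}R_{S_j},\qquad\nu_j(\xi)=\sum_{i=1}^k\lambda_{ij}|w_i(y_j)\cdot\xi|,\qquad S_j=\{\xi:(y_j,\xi)\in S\}. \]
We call $V_1,\dots,V_N$ a \emph{$d$-list} of complexity $B$. Let $P(d,\beta)$ be the assertion that, for every $B$, all such lists satisfy
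\[ \norm{\max_jV_jf}_2^2\les_{B,\beta}N^\beta\norm f_2^2. \]
By Lemma \ref{lem:frame} with $s=1$, each $V_j$ has norm $O(1)$, so $P(d,1)$ is true.

\begin{prop}\label{prop:list}
If $d\leq1$, then $P(d,\beta)$ holds for all $\beta>0$, and in case (A) one may replace $N^\beta$ by $\log^2(2N)$. If $d\geq2$, then $P(d,1-1/d)$ holds.
\end{prop}

Take $k=1$, $w_1(y)=y$, and either $S=Z\times\R^n$ or $S=\{\pm y\cdot\xi>0\}$. By \eqref{eqn:dom}, the proposition gives Theorem \ref{thm:var} for $p=2$. The range $1<p<2$ follows as in Section \ref{sec:interp}.

We prove the proposition by induction on $d$. If $d=0$, then $Z$ has $O(1)$ points and Lemma \ref{lem:frame} applies. Let $d\geq1$.

\subsection{Normal form}
We may split $Z$ into $O(1)$ tame pieces, and the induction hypothesis disposes of those of dimension less than $d$. So we may assume that $Z$ is an open cell in $\R^d$. Write its points as $y=(z,t)\in\R^{d-1}\times\R$.

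Set $w_{i,0}=w_i$. Given $w_{i,\alpha}$, split $Z$ again, so that each coordinate of $w_{i,\alpha}$ is $C^1$ and is either identically zero or nowhere zero. Let $u_{i,\alpha}$ be the absolute value of its first nonzero coordinate, or $1$ if there is none, and define
\begin{equation}\label{eqn:der}
w_{i,\alpha+1}=\partial_t(w_{i,\alpha}/u_{i,\alpha}).
\end{equation}
By induction on $\alpha$, the first $\alpha$ coordinates of $w_{i,\alpha}$ vanish. Thus $w_{i,n}=0$. We are reduced to lists in \emph{normal form}: $Z$ is an open cell, and \eqref{eqn:der} holds on $Z$ with tame $C^1$ maps $w_{i,\alpha}$ and tame $C^1$ functions $u_{i,\alpha}>0$.

The next lemma is a version of Thom's lemma and of Taylor's formula for these derivatives.

\begin{lem}\label{lem:fibre}
Fix $z$, a compact interval $I$ with $\{z\}\times I\subset Z$, and signs $\sigma_{i,\alpha}=\pm1$ for $0\leq\alpha<n$. Put $\sigma_{i,n}=1$ and
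\[ J(\xi)=\{t\in I:\sigma_{i,\alpha}\,w_{i,\alpha}(z,t)\cdot\xi\geq0\text{ for all }i,\alpha\}. \]
Then $J(\xi)$ is empty or a compact interval.

Moreover, let $a\leq t\leq b$ be points of $I$. Put $e_{i,\alpha}=a$ if $\sigma_{i,\alpha}=\sigma_{i,\alpha+1}$, and $e_{i,\alpha}=b$ otherwise. There are $\theta_{i,\alpha}\geq0$, independent of $\xi$, such that
\[ |w_i(z,t)\cdot\xi|=\sum_{\alpha<n}\theta_{i,\alpha}|w_{i,\alpha}(z,e_{i,\alpha})\cdot\xi|\qquad\text{whenever }a,b\in J(\xi). \]
\end{lem}
\begin{proof}
It suffices to treat one $i$, which we drop from the notation. Let $g_\alpha(t)=\sigma_\alpha w_\alpha(z,t)\cdot\xi$, so that $g_n=0$ and
\[ (g_\alpha/u_\alpha)'=\sigma_\alpha\sigma_{\alpha+1}g_{\alpha+1}. \]
On an interval where $g_{\alpha+1}\geq0$, the function $g_\alpha/u_\alpha$ is monotone. Hence the condition $g_\alpha\geq0$ cuts out a subinterval, and downward induction on $\alpha$ proves the first claim.

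By the choice of $e_\alpha$, for every $t\in[a,b]$,
\[ \frac{g_\alpha(t)}{u_\alpha(t)}=\frac{g_\alpha(e_\alpha)}{u_\alpha(e_\alpha)}+\int_{\min(t,e_\alpha)}^{\max(t,e_\alpha)}g_{\alpha+1}. \]
Downward induction now expresses $g_0(t)$ as a linear combination of the numbers $g_\alpha(e_\alpha)$, with nonnegative coefficients that do not depend on $\xi$. These numbers are all nonnegative when $a,b\in J(\xi)$.
\end{proof}

The \emph{type} of $(y,\xi)\in Z\times\R^n$ consists of the value $\ind_S(y,\xi)$ and the signs of the numbers $w_{i,\alpha}(y)\cdot\xi$, with zero counted as positive. There are $O(1)$ types, and each occupies a tame set. For $Q\subset\{1,\dots,N\}$, define
\begin{equation}\label{eqn:WQ}
W_Q=\{\xi:\text{the pairs $(y_j,\xi)$, $j\in Q$, do not all have the same type}\}.
\end{equation}
This is empty if $Q$ is a singleton.

We shall verify \eqref{eqn:node} for these sets. The complement of $W_Q$ splits into $O(1)$ sets $E$ according to the common type. If the type has $\ind_S=0$, then $V_jR_E=0$ for $j\in Q$. It therefore suffices to treat functions $g$ such that
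\begin{equation}\label{eqn:pure}
\begin{gathered}
\wh g=0\text{ off }E,\qquad V_jg=U_{\nu_j}g\quad(j\in Q),\\
\sigma_{i,\alpha}\,w_{i,\alpha}(y_j)\cdot\xi\geq0\quad(j\in Q,\ \xi\in E),
\end{gathered}
\end{equation}
where the signs $\sigma_{i,\alpha}$ are fixed.

\subsection{The case $d=1$}
Here $Z$ is an interval. Order the points so that $y_1\leq\dots\leq y_N$. Form a tree with $O(\log 2N)$ levels by repeatedly halving $\{1,\dots,N\}$ into blocks of consecutive integers. For each $\xi$, the type of $(y,\xi)$ changes $O(1)$ times as $y$ increases. Hence $\xi$ belongs to $W_Q$ for $O(1)$ blocks of each level, and
\[ \sum_{Q\in\cP_l}\norm{R_{W_{Q^+}}f}_2^2\les\norm f_2^2. \]
In the situation \eqref{eqn:pure}, apply Lemma \ref{lem:fibre} with $a=\min_{j\in Q}y_j$ and $b=\max_{j\in Q}y_j$. It shows that on $E$, all the $\nu_j$ with $j\in Q$ agree with gauges on the same $kn$ vectors $w_{i,\alpha}(e_{i,\alpha})$. By \eqref{eqn:local} and Lemma \ref{lem:frame}, we have \eqref{eqn:node} with $\Lambda\les1$ in case (A), and with $\Lambda(s)\les s^\epsilon$ in case (S). Lemma \ref{lem:tree} then gives the proposition for $d=1$.

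\subsection{Construction of the tree}
For the rest of this section, $d\geq2$.

\begin{lem}\label{lem:part}
For every list in normal form and every nonzero $f\in L^2$, there is a tree on $\{1,\dots,N\}$ for which the sets \eqref{eqn:WQ} satisfy \eqref{eqn:tree} with $\rho=2$.
\end{lem}
\begin{proof}
We use Guth's theorem \cite{Guth} in the following form. Given a finite set $H$ of algebraic hypersurfaces of bounded degree in $\R^d$ and a number $D\geq1$, there is a nonzero polynomial of degree at most $D$ such that each component of the complement of its zero set meets $O(\#H/D)$ members of $H$.

The list of types of $(y_1,\xi),\dots,(y_N,\xi)$ divides $\R^n$ into finitely many classes of $\xi$, say $K$ of them. Each $W_Q$ is a union of classes. From each class $A$ choose one point, and repeat it $\lceil K\mu_f(A)\rceil$ times. This produces a multiset $X$ with
\[ \#X\leq2K,\qquad\mu_f(W_Q)\leq\#(W_Q\cap X)/K\quad\text{for all }Q. \]

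The type of $(y,\xi)$ is determined by the signs, in $\{-,0,+\}$, of $O(1)$ polynomials $p(y,\xi)$ of bounded degree. Let $\eta>0$ be smaller than all nonzero values $|p(y_j,\xi)|$ with $\xi\in X$. For each element $\xi$ of $X$ put
\[ F_\xi(y)=\ell_\xi(y)\prod_p\big(p(y,\xi)^2-\eta^2\big). \]
Here $\ell_\xi$ is a generic affine function, chosen separately for each repetition so that the zero sets of the $F_\xi$ are distinct hypersurfaces. None of these contains any $y_j$. If $y_j$ and $y_{j'}$ lie in one component of $\{F_\xi\neq0\}$, then $(y_j,\xi)$ and $(y_{j'},\xi)$ have the same type, by the choice of $\eta$.

For $0\leq l<L$, let $G_l$ be Guth's polynomial for these hypersurfaces and $D=2^l$. Move each $y_j$ to a point $\tilde y_j$ at which no $G_l$ vanishes, without leaving its component of the set where all $F_\xi$ are nonzero. Let $\cP_l$ group the indices $j$ according to the component of $\{G_0\cdots G_l\neq0\}$ that contains $\tilde y_j$, and let $\cP_L$ consist of singletons. These partitions are nested. The product $G_0\cdots G_l$ has degree less than $2^{l+1}$, so $\#\cP_l\les2^{dl}$ by the Milnor--Thom theorem \cite{BPR}.

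Finally, let $Q\in\cP_l$. The points $\tilde y_j$, $j\in Q$, lie in one component of $\{G_l\neq0\}$. If $\xi\in W_Q\cap X$, then the zero set of $F_\xi$ meets this component. Thus $\#(W_Q\cap X)\les2^{-l}K$.
\end{proof}

\subsection{A gain on each part}
We need a counting lemma, whose proof is postponed to Section \ref{sec:count}.

\begin{lem}\label{lem:count}
There is $c=c(d,B)\in(0,1]$ with the following property. Let $\phi_1,\dots,\phi_K:\R^{d-1}\to\R$ be semialgebraic functions of complexity at most $B$, and let $1\leq q\leq K$. Among the sets
\[ \{i:\phi_i(z)>\tau\},\qquad(z,\tau)\in\R^{d-1}\times\R, \]
there are $O(K^d(q/K)^c)$ distinct ones with at most $q$ elements.
\end{lem}

In the next two lemmas we assume that $P(d,\beta)$ holds for some $\beta\in[1-1/d,1]$. Given $c\in(0,1]$, we write
\begin{equation}\label{eqn:gamma}
\gamma=\big(1-d(1-\beta)\big)+c(1-\beta)\in(0,1].
\end{equation}

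\begin{lem}\label{lem:chain}
Let $\phi:\R^{d-1}\times\R^n\to\R$ be tame, and let $c$ be the exponent of Lemma \ref{lem:count} for the functions $\phi(\cdot,\xi)$. Let $(V_j)$ be a $d$-list of bounded complexity with at most $s$ terms. Suppose that $r\geq1$ and that the sets $A_j=\{\xi:\phi(z_j,\xi)>\tau_j\}$ satisfy $\mu_g(A_j)\leq1/r$. Then
\[ \norm{\max_jV_jR_{A_j}g}_2^2\les s^\beta r^{-\gamma}\log^3(2s)\,\norm g_2^2. \]
\end{lem}
\begin{proof}
Assume $\norm g_2=1$, and measure the distance between two sets by $\mu_g(A\triangle A')$. For $l\geq0$ let $\theta_l=2^{-l}/r$, and let $\cN_l$ be a maximal $\theta_l$-separated subfamily of $\{A_j\}$. We claim that
\begin{equation}\label{eqn:pack}
\#\cN_l\les\big(\theta_l^{-1}\log2s\big)^dr^{-c}.
\end{equation}
Draw $K=\lceil4\theta_l^{-1}\log2s\rceil$ independent points from $\mu_g$. The probability that two members of $\cN_l$ contain exactly the same sample points is at most $s^2e^{-\theta_lK}\leq1/16$. By two applications of Markov's inequality, with probability at least $1/2$, at least half of the members contain at most $4K/r$ sample points. Fix a sample for which the first event fails and the second one occurs. Lemma \ref{lem:count} with $q=\min(K,4K/r)$ gives \eqref{eqn:pack}.

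Let $L=\lceil\log_2s\rceil$. For $A\in\cN_l$ with $l\geq1$, let $A^+$ be a nearest member of $\cN_{l-1}$, and for $A\in\cN_0$ let $A^+=\emptyset$. In either case $\mu_g(A\triangle A^+)\leq2\theta_l$. Let $A_{j,L}$ be a member of $\cN_L$ nearest to $A_j$, and put $A_{j,l-1}=A_{j,l}^+$. Then
\[ R_{A_j}g=(R_{A_j}-R_{A_{j,L}})g+\sum_{l=0}^L(R_{A_{j,l}}-R_{A_{j,l}^+})g. \]
For the first term, we have
\[ \sum_j\norm{V_j(R_{A_j}-R_{A_{j,L}})g}_2^2\les s\theta_L\leq r^{-1}\leq r^{-\gamma}. \]
For the $l$-th term of the sum, group the indices according to the value of $A_{j,l}$, and apply $P(d,\beta)$ to each group. By H\"older's inequality and \eqref{eqn:pack},
\begin{align*}
\norm{\max_jV_j(R_{A_{j,l}}-R_{A_{j,l}^+})g}_2^2&\les\theta_l\sum_{A\in\cN_l}(\#\{j:A_{j,l}=A\})^\beta\leq\theta_l\,s^\beta(\#\cN_l)^{1-\beta}\\
&\les s^\beta\,\theta_l^{1-d(1-\beta)}r^{-c(1-\beta)}\log2s\leq s^\beta r^{-\gamma}\log2s.
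\end{align*}
Here we used $0\leq d(1-\beta)\leq1$ and $\theta_l\leq1/r$. The triangle inequality over the $O(\log2s)$ terms finishes the proof.
\end{proof}

Let $\kappa=1/(4d^2)$. The induction hypothesis implies
\begin{equation}\label{eqn:IH}
P(d-1,\,1-1/d-3\kappa),
\end{equation}
because this exponent exceeds $1-1/(d-1)$.

\begin{lem}\label{lem:gain}
There is $c\in(0,1]$, depending only on $n,d,B$, such that every list in normal form satisfies \eqref{eqn:node}, for the sets \eqref{eqn:WQ}, with
\[ \Lambda(s)\les s^{\beta-\kappa\gamma^2/4}. \]
\end{lem}
\begin{proof}
Let $s=\#Q$, let $g$ satisfy \eqref{eqn:pure} with $\norm g_2=1$, and write $y_j=(z_j,t_j)$. Define
\[ I(z)=\{t:|t|\leq1/\eta,\ \{z\}\times(t-\eta,t+\eta)\subset Z\}, \]
where $\eta>0$ is so small that $t_j\in I(z_j)$ for all $j$. Each $I(z)$ is empty or a compact interval. Let $J(z,\xi)$ be the set of Lemma \ref{lem:fibre} for $I=I(z)$ and the signs in \eqref{eqn:pure}. Write $J(z,\xi)=[a(z,\xi),b(z,\xi)]$ when this set is nonempty, and put $a=b=0$ otherwise. The functions $a$ and $b$ are tame, and \eqref{eqn:pure} says that
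\begin{equation}\label{eqn:inside}
t_j\in J(z_j,\xi)\qquad(j\in Q,\ \xi\in E).
\end{equation}
Let $c$ be an exponent for which Lemma \ref{lem:count} applies to the functions $a(\cdot,\xi)$ and to the functions $-b(\cdot,\xi)$. It does not depend on $\beta$.

\emph{Choice of endpoints.} Put $r'=s^\kappa$ and $r=s^{\kappa\gamma/2}$. For each $j\in Q$, choose a quantile $\tau\in[-\infty,\infty)$ with
\[ \mu_g\{a(z_j,\cdot)>\tau\}\leq1/r\leq\mu_g\{a(z_j,\cdot)\geq\tau\}. \]
A sample of $\lceil r\log2s\rceil$ independent points from $\mu_g$ misses the set on the right with probability at most $1/(2s)$. So some sample $X\subset E$ meets these sets for all $j\in Q$. In other words, there are $\xi_j\in X$ such that
\[ a_j=a(z_j,\xi_j),\qquad A_j=\{\xi:a(z_j,\xi)>a_j\}\quad\text{satisfy}\quad\mu_g(A_j)\leq1/r. \]
In the same way, there are a set $X'\subset E$ of at most $\lceil r'\log2s\rceil$ points and $\xi_j'\in X'$ such that
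\[ b_j=b(z_j,\xi'_j),\qquad A'_j=\{\xi:b(z_j,\xi)<b_j\}\quad\text{satisfy}\quad\mu_g(A'_j)\leq1/r'. \]
By \eqref{eqn:inside}, $a_j\leq t_j\leq b_j$. Let $C_j=\R^n\setminus(A_j\cup A_j')$. Then
\[ U_{\nu_j}g\leq U_{\nu_j}R_{A_j}g+U_{\nu_j}R_{\R^n\setminus A_j}R_{A'_j}g+U_{\nu_j}R_{C_j}g. \]
We bound the square of the $L^2$-norm of the maximum of each term over $j\in Q$.

\emph{The first term.} Lemma \ref{lem:chain} gives the bound
\[ s^\beta r^{-\gamma}\log^3(2s)=s^{\beta-\kappa\gamma^2/2}\log^3(2s). \]

\emph{The second term.} Group the indices according to the value of $\xi_j$. Within one group, the operators $U_{\nu_j}R_{\R^n\setminus A_j}$ form a $d$-list of bounded complexity. Applying Lemma \ref{lem:chain} to each group, with $\phi=-b$, we get the bound
\[ \#X\cdot s^\beta(r')^{-\gamma}\log^3(2s)\les s^{\beta-\kappa\gamma/2}\log^4(2s). \]

\emph{The third term.} If $\xi\in E\cap C_j$, then $a_j,b_j\in J(z_j,\xi)$. By Lemma \ref{lem:fibre}, $\nu_j$ agrees on $E\cap C_j$ with a gauge $\tilde\nu_j$ on the vectors $w_{i,\alpha}(z_j,a_j)$ and $w_{i,\alpha}(z_j,b_j)$. By \eqref{eqn:local}, we may replace $\nu_j$ by $\tilde\nu_j$.

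Group the indices according to the value $(\zeta,\zeta')$ of $(\xi_j,\xi_j')$. Within one group, the operators $U_{\tilde\nu_j}R_{C_j}$ form a $(d-1)$-list of bounded complexity. Indeed, the parameter set consists of those $z\in\R^{d-1}$ for which $J(z,\zeta)$ and $J(z,\zeta')$ are nonempty. The maps are $w_{i,\alpha}(z,a(z,\zeta))$ and $w_{i,\alpha}(z,b(z,\zeta'))$. The frequency set is defined by $a(z,\xi)\leq a(z,\zeta)$ and $b(z,\xi)\geq b(z,\zeta')$. Hence \eqref{eqn:IH} gives the bound
\[ \#X\cdot\#X'\cdot s^{1-1/d-3\kappa}\les s^{\beta-\kappa}\log^2(2s). \]

Since $0<\gamma\leq1$, each of the three bounds is $O(s^{\beta-\kappa\gamma^2/4})$.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:list}}
Lemmas \ref{lem:sum}, \ref{lem:tree} and \ref{lem:part} have the following consequence. If a list in normal form satisfies \eqref{eqn:node} for all $Q$ with $\Lambda(s)\les s^{\beta'}$, where $0<\beta'\leq1$ and $\beta'\neq1-1/d$, then
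\begin{equation}\label{eqn:boot}
\norm{\max_jV_jf}_2^2\les N^{\max(\beta',\,1-1/d)}\norm f_2^2.
\end{equation}

Let $\beta_*$ be the infimum of those $\beta\in[1-1/d,1]$ for which $P(d,\beta)$ holds. Suppose that $\beta_*>1-1/d$, and put $\gamma_*=1-d(1-\beta_*)>0$. For $\beta\geq\beta_*$, \eqref{eqn:gamma} gives $\gamma\geq\gamma_*$, whatever the value of $c$. Choose $\beta<\beta_*+\kappa\gamma_*^2/4$ for which $P(d,\beta)$ holds. By Lemma \ref{lem:gain}, we then have \eqref{eqn:node} with some exponent $\beta'\in(1-1/d,\beta_*)$ that is independent of $B$. By \eqref{eqn:boot}, $P(d,\beta')$ holds, which is a contradiction. Therefore $P(d,\beta)$ holds for every $\beta>1-1/d$.

Now fix $B$, and with it the number $c$ of Lemma \ref{lem:gain}. For $1-1/d<\beta\leq1-1/(2d)$ we have $\gamma\geq c/(2d)$. If $\beta$ is close enough to $1-1/d$, then
\[ \beta'=\beta-\kappa\gamma^2/4<1-1/d. \]
Lemma \ref{lem:gain} and \eqref{eqn:boot} give the bound $N^{1-1/d}$. As $B$ was arbitrary, $P(d,1-1/d)$ holds. \qed

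\section{Counting small sets: Proof of Lemma \ref{lem:count}}\label{sec:count}
For surfaces in general position, a stronger bound follows from Sharir's theorem \cite{Sh} and the sampling method of Clarkson and Shor \cite{CS}. Any $c>0$ suffices for us, so we give a direct proof that needs no such assumption. We begin with a statement which, in the language of model theory, reflects the known bound of dp-rank by dimension.

Let $G_0,\dots,G_k$ be finite families of functions on $\R^{d-1}$. A point $z$ \emph{realizes} $(g_0,\dots,g_k)\in G_0\times\dots\times G_k$ if, for each $i$, the value $g_i(z)$ is strictly larger than the values at $z$ of all other members of $G_i$.

\begin{lem}\label{lem:rank}
For all $k\geq0$ and $B,B'$, there is an integer $\ell\geq1$ with the following property. Let $X\subset\R^{d-1}$ be semialgebraic, of dimension at most $k$ and complexity at most $B'$. Let each of $G_0,\dots,G_k$ consist of $\ell$ semialgebraic functions of complexity at most $B$. Then some element of $G_0\times\dots\times G_k$ is not realized by any point of $X$.
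\end{lem}
\begin{proof}
We use induction on $k$. If $k=0$, then $X$ has a bounded number of points, and each of them realizes at most one element.

Let $k\geq1$. For $g,g'\in G_k$, let $X_{g,g'}$ be the boundary of $\{z\in X:g(z)>g'(z)\}$ relative to $X$. It has dimension at most $k-1$ and complexity at most some $B''=B''(B,B')$. Let $\ell'$ be the integer that the lemma provides for $k-1$, $B$ and $B''$. Suppose that $\ell\geq\ell'$ and that every element of $G_0\times\dots\times G_k$ is realized in $X$.

Choose subfamilies $G'_i\subset G_i$ of size $\ell'$ for $i<k$. For $h\in G_0'\times\dots\times G'_{k-1}$, let $X(h)$ be the set of points of $X$ that realize $h$ with respect to these subfamilies. It has at most $C$ components, where $C$ does not depend on $\ell$. For each $g\in G_k$ and each $h$, select a component of $X(h)$ containing a point at which $g$ is the strict maximum of $G_k$.

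If $\ell>C^{(\ell')^k}$, then two distinct members $g,g'$ of $G_k$ select the same component for every $h$. The function $g-g'$ takes both signs on each selected component, so $X_{g,g'}$ meets every $X(h)$. This contradicts the choice of $\ell'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
\emph{Step 1: regularization.} For each set $F$ to be counted, choose $(z_F,\tau_F)$ such that $\phi_i(z_F)>\tau_F$ for $i\in F$ and $\phi_i(z_F)<\tau_F$ for $i\notin F$. We are free to change the $\phi_i$, provided that their values at the finitely many points $z_F$ change by sufficiently little.

The graph of $\phi_i$ is a union of $O(1)$ sets defined by equations and strict inequalities $p>0$. Replace each such inequality by $p\geq\eta$ with $\eta>0$ small, and intersect with a large closed ball. We obtain a compact tame subset $Y_i$ of the graph that contains all the points $(z_F,\phi_i(z_F))$. The function
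\[ z\mapsto\max_{(z',u)\in Y_i}\big(u-\lambda|z-z'|\big) \]
is continuous and tame. By compactness, its value at $z_F$ tends to $\phi_i(z_F)$ as $\lambda\to\infty$. So we may assume that the $\phi_i$ are continuous.

The image of a semialgebraic map from $\R^{d-1}$ to $\R^d$ has measure zero. Apply this to the maps $(\phi_{i_1}-\phi_{i_0},\dots,\phi_{i_d}-\phi_{i_0})$. After adding small generic constants to the $\phi_i$, we may assume that no $d+1$ of them agree at any point.

\emph{Step 2: reduction to ties.} For a nonempty set $I$ of indices, let $X_I$ be the set on which the functions $\phi_i$, $i\in I$, all agree, and let $\phi_I$ be their common value. It is empty if $\#I>d$, and it has $O(1)$ components in any case. Call $(I,Y)$ \emph{terminal} if $Y$ is a component of $X_I$ and $\phi_i\neq\phi_I$ throughout $Y$ for every $i\notin I$. In this case the set $F(I,Y)=\{i:\phi_i(z)>\phi_I(z)\}$ is the same for all $z\in Y$.

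We claim that each set $F$ to be counted, other than $\{1,\dots,K\}$, satisfies
\begin{equation}\label{eqn:term}
F(I,Y)\subset F\subset F(I,Y)\cup I
\end{equation}
for some terminal pair. Start at $z=z_F$, and let $I$ be the set of indices attaining $\max_{i\notin F}\phi_i(z)$. Then $z\in X_I$, and
\[ I=\{i:\phi_i(z)=\phi_I(z)\},\qquad\{i:\phi_i(z)>\phi_I(z)\}\subset F\subset\{i:\phi_i(z)\geq\phi_I(z)\}. \]
Let $Y$ be the component of $X_I$ containing $z$. If $(I,Y)$ is not terminal, move $z$ along a path in $Y$ until a new function first agrees with $\phi_I$, and enlarge $I$ accordingly. By continuity, the displayed relations persist. Since $\#I\leq d$, the process ends at a terminal pair, which proves the claim.

A terminal pair serves at most $2^d$ sets $F$ in \eqref{eqn:term}. The number of terminal pairs with $\#I<d$ is $O(K^{d-1})$, which is acceptable for any $c\leq1$. It remains to bound the cardinality of the family $\mathcal H$ of $d$-element sets $I$ that belong to a terminal pair with $\#F(I,Y)\leq q$. Fix one such $Y$ for each $I\in\mathcal H$.

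\emph{Step 3: sampling.} Keep each index independently with probability $\theta=1/(2q)$, and let $K'$ be the number of indices kept. Say that $I\in\mathcal H$ \emph{survives} if all of $I$ is kept and no element of $F(I,Y)$ is kept. This has probability at least $\theta^d(1-\theta)^q\geq\theta^d/2$.

If $I$ survives, then at the points of $Y$ the functions indexed by $I$ strictly exceed all other functions that are kept. Let $\ell$ be given by Lemma \ref{lem:rank} for $X=\R^{d-1}$ and $k=d-1$. By that lemma, the $d$-uniform hypergraph of surviving sets contains no complete $d$-partite hypergraph with $\ell$ vertices in each class. A theorem of Erd\H{o}s \cite{Er} states that such a hypergraph on $K'$ vertices has $O((K')^{d-c})$ edges, where $c=\ell^{1-d}$. Taking expectations and using $\theta K\geq1/2$, we obtain
\[ \theta^d\,\#\mathcal H\les\mathbb E\,(K')^{d-c}\les(\theta K)^{d-c}. \]
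Therefore $\#\mathcal H\les K^d(q/K)^c$.
\end{proof}

\end{document}
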